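\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Prime points on cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a positive proportion of all cubic surfaces over $\Q$ the points with four prime coordinates are Zariski dense. Every non-singular cubic surface with a rational point acquires this property after a linear change of variables. The proofs rest on a Maynard--Tao theorem for binary cubic forms.
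\end{abstract}

\maketitle

\section{Introduction}

This paper is about points on cubic surfaces all of whose coordinates are prime.

We call an integer $n$ prime if $|n|$ is a prime number. A \emph{prime point} of a cubic surface $S\subset\PP^3$ over $\Q$ is a point $[\mathbf{x}]\in S$, where $\mathbf{x}\in\Z^4$ is primitive and $x_0,\dots,x_3$ are all prime. The saturation number $r(S)$ is the least $r$ for which the primitive solutions with at most $r$ prime factors in $x_0x_1x_2x_3$ are Zariski dense. If the prime points are dense then $r(S)\leq4$. A smaller value is possible only if there is a dense set of solutions with a coordinate $\pm1$.

The saturation problem goes back to Bourgain, Gamburd and Sarnak \cite{BGS}. Wang \cite{W} proved that the Fermat cubic surface has saturation number at most $20$, and conjectured that the true value is $4$. Sofos and Wang \cite{SW} proved finiteness for unirational varieties, and Wang and Yao \cite{WY} gave bounds for several singular cubic surfaces. Rydin Myerson \cite{RM} surveys the subject, and also considers linear changes of variables. These results produce almost primes. The circle method reaches primes for general cubic forms only in many variables; see Liu and Zhao \cite{LZ}. Holdridge \cite{Ho} found any fixed number of prime points on almost all Fano hypersurfaces satisfying the local conditions, but cubic surfaces are excluded from that theorem. We know of no earlier example of a non-singular cubic surface whose prime points are Zariski dense.

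Our main results show that such surfaces are abundant. For $g\in\mathrm{GL}_4(\Q)$ let $gS$ be the image of $S$ under $\mathbf{x}\mapsto g\mathbf{x}$. Integral matrices and forms are ordered by the largest absolute value of a coefficient, and a positive proportion means a set of positive lower density.

\begin{thm}\label{t1}
Let $S$ be a non-singular cubic surface with a rational point. Then for a positive proportion of integral $4\times4$ matrices $g$, the prime points of $gS$ are dense in a non-empty open subset of $(gS)(\R)$. In particular they are Zariski dense, and $r(gS)\leq4$.
\end{thm}

\begin{thm}\label{t2}
A positive proportion of integral quaternary cubic forms define a non-singular surface $S$ whose prime points are Zariski dense, so that $r(S)\leq4$.

Moreover, for each $\varepsilon>0$ there is a finite set $\mathcal{G}\subset\mathrm{GL}_4(\Q)$ with the following property. Outside a set of forms of upper density at most $\varepsilon$, whenever $S$ has a rational point, the prime points of $gS$ are Zariski dense for some $g\in\mathcal{G}$.
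\end{thm}

Browning and Zanoli \cite{BZ} have shown that more than $99.99\%$ of cubic surfaces have a rational point, so the second assertion applies to nearly all surfaces. Our proof needs only the earlier result of Bhargava \cite{Bh} on plane cubics.

We find the prime points on tangent plane sections. These are rational curves of degree three, so we need several binary cubic forms to be prime at once.

\begin{thm}\label{t3}
There are absolute constants $c>0$ and $k_0$ with the following property. Let $k\geq k_0$, and let $F_1,\dots,F_k\in\Z[x,y]$ be irreducible, pairwise non-proportional cubic forms whose product has no fixed prime divisor. Then every non-empty open cone in $\R^2$ contains infinitely many primitive $v\in\Z^2$ for which at least $c\log k$ of the numbers $F_i(v)$ are prime.
\end{thm}

For example, for every $m$ there are distinct positive integers $a_1,\dots,a_m$ such that the $m$ numbers $x^3+a_iy^3$ are infinitely often all prime. Prime values of one cubic form are due to Heath-Brown \cite{HB} and to Heath-Brown and Moroz \cite{HM1,HM2}. Green and Sawhney \cite{GS} and Achenjang and Woo \cite{AW} have treated one quadratic form together with linear forms.

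Theorem \ref{t3} is proved with the sieve of Maynard \cite{M} and Tao. This requires counting prime values of one cubic form subject to congruences whose moduli are a power of the size of $v$. Our Type I and Type II ranges are those of \cite{HB}, as is the use of the vector product and the large sieve in the Type II sum. The new point is that the extra congruences can be carried through that sum by a bound for rows and columns, at the cost of divisor functions only. We then detect primes by comparing factorisation patterns, in the spirit of Harman's sieve \cite{Ha}. The idea of seeking prime points on a rational curve was used, with lines, by Br\"udern, Dietmann, Liu and Wooley \cite{BDLW}. Here the geometric difficulty is to find many curves free of local obstructions without knowing weak approximation on $S$.

The sieve does not say which of the forms are prime. Thus Theorem \ref{t1} gives the bound conjectured by Wang for a positive proportion of the linear models of the Fermat surface, but the conjecture in the diagonal coordinates remains open.

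The letter $p$ denotes a positive prime, $\gamma$ is Euler's constant, and $\mu$ and $\tau$ are the M\"obius and divisor functions. We write $e(t)=e^{2\pi it}$, and $m\sim M$ in a range of summation means $M\leq m<2M$. In estimates, $\varepsilon$ is arbitrarily small and $C$ is a constant that may change from line to line.

\section{Binary cubic forms}

\subsection{Preliminary steps}

Fix forms and a cone as in Theorem \ref{t3}. Let $K_i$ be the cubic field defined by $F_i$, and fix integral ideals representing its ideal classes. Let $W$ be the product of the primes which are at most $100k$, or divide the norm of one of these ideals, or divide the discriminant or leading coefficient of $F_1\cdots F_k$. Choose $v_0\in\Z^2$ with $\prod_iF_i(v_0)$ coprime to $W$. Let $\Phi\geq0$ be a non-zero smooth function whose support is compact, lies in the cone, and avoids the real zeros of $F_1\cdots F_k$.

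Let $X\to\infty$ and put
\[
N=X^3,\qquad \LL=\log X,\qquad z=N^{\theta},
\]
where $\theta>0$ will be a small absolute constant. Implied constants and terms $o(1)$ may depend on all the fixed data, unless we say otherwise. A quantity is \emph{negligible} if it is $O_A(X^2\LL^{-A})$ for every $A$. Write
\[
\langle f\rangle=\sum_{\substack{v\in\Z^2\ \text{primitive}\\ v\equiv v_0\,(W)}}\Phi(v/X)f(v),
\qquad
Z=\frac{X^2}{W^2}\prod_{p\nmid W}(1-p^{-2})\int\Phi .
\]

A primitive vector $v$ has reductions $v_p\in\PP^1(\F_p)$. We model these, for $p\nmid W$, by independent uniformly distributed points, and write $\E$ for the expectation. For each $p\nmid W$ the events $p\mid F_i(v)$ are pairwise disjoint. They have probability $g_i(p)=n_i(p)/(p+1)$, where $n_i(p)$ is the number of prime ideals of norm $p$ in $K_i$.

Until Section 2.5, $F$ denotes one of the forms and $G$ the product of the others. Let $d$ be squarefree and coprime to $W$, and let $\rho=(\rho_p)_{p\mid d}$ be a family of zeros $\rho_p\in\PP^1(\F_p)$ of $G$. Let $\Lambda(d,\rho)$ be the lattice of $v\in\Z^2$ which lie on the line $\rho_p$ modulo each $p\mid d$. A \emph{weight} is a real function
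\begin{equation}\label{weight}
w(v)=\sum_{d<z}\sum_{\rho}\lambda(d,\rho)\one[v\in\Lambda(d,\rho)],\qquad \lambda(d,\rho)\ll\tau(d)^C,
\end{equation}
which is non-negative on primitive vectors. For all $v\neq0$ we have $w(v)\ll\tau(G(v))^C$. We shall use the standard bound
\begin{equation}\label{div}
\sum_{0<|v|\ll X}\tau(F(v)G(v))^C\ll X^2\LL^{O(1)}.
\end{equation}

Let $K=\Q(\eta)$, where $F(\eta,1)=0$, and let $\OO$ be its ring of integers. Let $\fd$ be the fractional ideal $(1,\eta)$. Since $F$ has content $1$, Gauss's lemma shows that for $v=(x,y)$ the integral ideal
\[
\fn_v=(x-\eta y)\fd^{-1}
\]
has norm $|F(v)|$. If $\Nm\fa$ is squarefree and coprime to $W$, the condition $\fa\mid\fn_v$ defines a lattice $\Lambda_\fa\subset\Z^2$ of index $\Nm\fa$. It is given by one zero of $F$ modulo each $p\mid\Nm\fa$. We write $\one_\fa$ for its indicator function.

An ideal is \emph{$y$-rough} if its norm is squarefree and has no prime factor below $y$. Let $\one_y(v)$ indicate that $\fn_v$ is $y$-rough, and let $\one'_y(v)$ indicate only that no prime below $y$ divides $F(v)$. For $y\geq z$ the difference is harmless. Indeed, a primitive $v$ with $p^2\mid F(v)$ lies in one of at most three lattices of index $p^2$. The number of primitive $v\ll X$ for which this holds with some $p\geq z$ is therefore
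\begin{equation}\label{sqf}
\ll\sum_{z\leq p\ll X^{3/2}}\Big(\frac{X^2}{p^2}+1\Big)\ll \frac{X^2}{z}+X^{3/2}.
\end{equation}

Fix a weight $w$ for each $X$. The expected value of $\langle w\one[F\text{ prime}]\rangle$ is
\begin{equation}\label{T}
T=e^{\gamma}\theta Z\,\E[w\one'_z].
\end{equation}
We assume that $T\gg X^2\LL^{-k}$, so that negligible terms are $o(T)$.

\subsection{Level of distribution}

\begin{lem}\label{l1}
Let $\delta>0$ and $\theta\leq\delta/30$. Then
\[
\sum_{\Nm\fa\leq N^{2/3-\delta}}\big|\langle w\one_\fa\rangle-Z\,\E[w\one_\fa]\big|
\]
is negligible, the sum being over ideals of squarefree norm coprime to $W$.
\end{lem}

\begin{proof}
Fix a term $(d,\rho)$ of \eqref{weight} and write $m=\Nm\fa$. If $(m,d)>1$, this term contributes zero to both quantities, so suppose that $(m,d)=1$. Detect primitivity by $\sum_{n\mid v}\mu(n)$, where $(n,W)=1$. For each squarefree $n$, the vector $v$ runs over a coset of the lattice
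\[
\Gamma=\Lambda_\fa\cap\Lambda(d,\rho)\cap nW\Z^2,\qquad \det\Gamma=\frac{W^2n^2md}{(n,md)}.
\]
The main terms $\mu(n)X^2(\det\Gamma)^{-1}\int\Phi$ sum over all $n$ to $Z\prod_{p\mid md}(p+1)^{-1}$, as required. After summation over $\fa$, the terms with $n>H$ contribute $O(X^{2+\varepsilon}/H)$, both to the counting function and to the main terms.

For $n\leq H$ we use Poisson summation. Put $q=dnW$, so that $q\Lambda_\fa\subset\Gamma\subset\Lambda_\fa$. The dual of $\Lambda_\fa$ is a rotation of $m^{-1}\Lambda_\fa$. Hence the error is
\[
\ll\frac{X^2}{m}\sum_{0\neq u\in\Lambda_\fa}\Big(1+\frac{X|u|}{qm}\Big)^{-3}.
\]
Each $u\neq0$ lies in $O(|u|^\varepsilon)$ of the lattices $\Lambda_\fa$, since $\fa\mid\fn_u$. The sum of the errors over $m\sim M$ is therefore
\[
\ll X^{2+\varepsilon}M^{-1}(qM/X)^2=q^2MX^\varepsilon.
\]
Summing over $M$, $n$, $d$ and $\rho$, and taking $H=N^{\delta/4}$, we obtain the total $O(z^3X^{2+\varepsilon}N^{-\delta/4})$. This is negligible.
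\end{proof}

\begin{lem}\label{l2}
Let $\theta\leq\sigma\leq\delta/30$ and $y=N^\sigma$. For $y$-rough ideals $\fa$ with $\Nm\fa\leq N^{2/3-2\delta}$ we have
\[
\langle w\one_\fa\one_y\rangle=\big(1+O(e^{-\delta/\sigma})+o(1)\big)\frac{e^{-\gamma}T}{\sigma\Nm\fa}+r_\fa,
\]
where the $O$-constant is absolute and $\sum_\fa|r_\fa|$ is negligible.
\end{lem}

\begin{proof}
By \eqref{sqf} we may replace $\one_y$ by $\one'_y$. The fundamental lemma \cite[Lemma 6.8]{FI} gives upper and lower bound sieve coefficients $\lambda_n^\pm$ for the primes below $y$. They are bounded by $1$, are supported on squarefree $n\leq N^\delta$, and satisfy
\[
\sum_n\lambda_n^\pm g(n)=\big(1+O(e^{-\delta/\sigma})\big)\prod_{p<y}(1-g(p))
\]
for every multiplicative $g$ with $g(p)=0$ for $p\mid W$ and $0\leq g(p)\leq3/(p-3k)$ otherwise. The constant is absolute because $p>100k$ when $p\nmid W$.

Put $s^\pm(v)=\sum_{n\mid F(v)}\lambda^\pm_n$. Since $w\geq0$, our sum lies between the two sums $\langle w\one_\fa s^\pm\rangle$. For primitive $v$, the condition $n\mid F(v)$ says that exactly one ideal of norm $n$ divides $\fn_v$. So Lemma \ref{l1} replaces these sums by
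\[
Z\,\E[w\one_\fa s^\pm]=(1+o(1))\frac{Z}{\Nm\fa}\E[ws^\pm].
\]

Now condition on which zero of $G$, if any, each $v_p$ equals. This fixes $w$. The events $p\mid F(v)$ remain independent, with probabilities at most $3/(p-3k)$. Applying the fundamental lemma conditionally, and using $w\geq0$ again, we get
\[
\E[ws^\pm]=\big(1+O(e^{-\delta/\sigma})\big)\E[w\one'_y].
\]
Finally, $w$ does not depend on the primes $p\geq z$. Mertens' theorem for $K$ therefore gives $\E[w\one'_y]=(\theta/\sigma+o(1))\E[w\one'_z]$.
\end{proof}

\subsection{The bilinear form}

A unitary character of $(K\otimes\R)^\times$ has the form $\psi_\infty(u)=\prod_\nu|u_\nu|^{it_\nu}(u_\nu/|u_\nu|)^{n_\nu}$, with $n_\nu\in\{0,1\}$ at real places. Put $\|\psi_\infty\|=\max_\nu(|t_\nu|,|n_\nu|)$. The \emph{size} of a unitary Hecke character $\psi$ is the larger of $\|\psi_\infty\|$ and the norm of its modulus.

\begin{lem}\label{l3}
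Let $\theta\leq\delta/30$ and $N^{1/3+\delta}\leq B^3\leq N^{1/2-\delta}$. For every $A$ there is an $A'$ with the following property. Let $a$ and $b$ be bounded functions supported on $z$-rough ideals, with $b$ supported on $\Nm\fb\sim B^3$. Suppose that
\begin{equation}\label{SW}
\sum_\fb b(\fb)\psi(\fb)\ll B^3\LL^{-A'}
\end{equation}
for all Hecke characters $\psi$ of size at most $\LL^{A'}$. Then
\[
\mathcal{B}:=\Big\langle w(v)\sum_{\fa\fb=\fn_v}a(\fa)b(\fb)\Big\rangle\ll X^2\LL^{-A}.
\]
\end{lem}

\begin{proof}
Put $\Delta=B^3/X$, so that $X^{3\delta}\leq\Delta\leq BX^{-2\delta}$. We may drop the condition that $v$ is primitive, since $\Nm\fa\,\Nm\fb$ is cubefree.

\emph{Step 1: coordinates.} The hypothesis \eqref{SW} survives restriction of $b$ to an ideal class. So we may suppose that $\fb\fc=(\beta)$, where $\fc$ is one of our fixed representatives. Choose a smooth compactly supported function $h$ on $(K\otimes\R)^\times$ such that $\sum_{\upsilon\in\OO^\times}h(\upsilon u)=1$ whenever $\Nm\fc\leq|\Nm u|\leq2\Nm\fc$. For $\beta\in\fc$ put
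\[
c(\beta)=b((\beta)\fc^{-1})h(\beta/B).
\]

Let $\ell:K\to\Q$ be the coefficient of $\eta^2$ in the basis $1,\eta,\eta^2$, and let $\fc^*=\{\alpha:\ell(\alpha\fc)\subset\Z\}$. Using dual bases, identify $\fc^*$ and $\fc$ with $\Z^3$ so that $\ell(\alpha\beta)=\alpha\cdot\beta$. At each $p\nmid W$, the completions of $\OO$, $\fd$, $\fc$ and $\fc^*$ all equal $\Z_p[\eta]$. If $c(\beta)\neq0$, then $\beta$ is a primitive vector, all its conjugates are of order $B$, and it generates $\fc/p\fc$ for every $p<z$.

The element $(x-\eta y)/\beta$ generates $\fa\fd\fc^{-1}$, so it is primitive in the lattice $\fd\fc^{-1}$. It therefore equals $r\alpha$, where $\alpha$ is primitive in $\fc^*$ and $r$ belongs to a fixed finite set of positive units of $\Z[1/W]$. We may fix $r$. Then $\alpha\cdot\beta=0$ and $v=V(\alpha,\beta)$, where the bilinear map $V$ is defined by
\[
V(\alpha,\beta)=(x,y)\quad\text{when}\quad r\alpha\beta=x-\eta y+r(\alpha\cdot\beta)\eta^2 .
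\]
Choose a power $W_1$ of $W$ with $W_1V(\Z^3,\Z^3)\subset W\Z^2$. Let $w^*(v)=w(v)$ for $v\in v_0+W\Z^2$, and $w^*(v)=0$ otherwise. Put
\[
\Omega(\alpha,\beta)=\Phi(V(\alpha,\beta)/X)\,w^*(V(\alpha,\beta)).
\]
The part of $\mathcal{B}$ under consideration is then
\[
\ll\sum_{\alpha\ \text{primitive}}\Big|\sum_{\alpha\cdot\beta=0}c(\beta)\Omega(\alpha,\beta)\Big|,
\]
and only vectors with $|\alpha|\asymp X/B$ occur.

\emph{Step 2: Cauchy's inequality.} Define
\[
\mathcal{U}=\sum_{\alpha\neq0}\ \sum_{\substack{\alpha\cdot\beta_1=\alpha\cdot\beta_2=0\\ \beta_1\times\beta_2\in\Z\alpha}}c(\beta_1)\overline{c(\beta_2)}\,\Omega(\alpha,\beta_1)\Omega(\alpha,\beta_2).
\]
If $\alpha$ has content $n$, the condition $\beta_1\times\beta_2\in\Z\alpha$ says that $\beta_1$ and $\beta_2$ give the same point of $\PP^2(\Z/n\Z)$. So the inner sum is always a sum of squares of absolute values, and for $n=1$ the condition is void. The square of the sum in Step 1 is therefore $O((X/B)^3\mathcal{U})$. It suffices to prove that
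\begin{equation}\label{goal}
\mathcal{U}\ll X^2\Delta\LL^{-2A}.
\end{equation}

Write $\beta_1\times\beta_2=D\alpha$, so that $D\ll\Delta$. Let $Y=\LL^{A_1}$ with $A_1$ large, and consider first the terms with $|D|\leq\Delta/Y$. Given $\alpha$, $\beta_1$ and $D$, the vector $\beta_2$ is determined modulo $\Z\beta_1$, which leaves $O(1)$ choices. By symmetry and the inequality $2|st|\leq s^2+t^2$, these terms contribute
\[
\ll\frac{\Delta}{Y}\sum_{\substack{\alpha\cdot\beta=0\\ c(\beta)\neq0}}\Omega(\alpha,\beta)^2 .
\]
Given $v=V(\alpha,\beta)$, the ideal $(\beta)$ divides a fixed multiple of $\fn_v$, so there are $O(\tau(F(v))^3)$ pairs $(\alpha,\beta)$. By \eqref{div} the contribution is $O(X^2\Delta\LL^C/Y)$. We fix $A_1$ so that this is acceptable.

\emph{Step 3: separation of variables.} For $|D|>\Delta/Y$ we sum over all pairs with $D\mid\beta_1\times\beta_2$, and put
\[
v_i=D^{-1}V(\beta_1\times\beta_2,\beta_i),\qquad u_i=\beta_i/B.
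\]
Pairs with $\beta_1\times\beta_2=0$ contribute nothing, since $\Phi(0)=0$. We have $v_i/X=(\Delta/D)V(u_1\times u_2,u_i)$. Thus $\Phi(v_1/X)\Phi(v_2/X)$ is a smooth function of $(u_1,u_2)$ whose derivatives of order $j$ are $O_j(Y^j)$ on bounded sets. After multiplying by a fixed cutoff, we may write it, for $u_1,u_2$ in the support of $h$, as
\[
\int_{\R^6}\Psi_D(\xi)e(\xi_1\cdot u_1-\xi_2\cdot u_2)\,d\xi,\qquad \Psi_D(\xi)\ll(1+|\xi|/Y)^{-20}.
\]
For $\xi\in\R^3$ put $c_\xi(\beta)=c(\beta)e(\xi\cdot\beta/B)$ and $\widehat{c}_\xi(t)=\sum_\beta c_\xi(\beta)e(t\cdot\beta)$. Put also
\[
E_\xi(q)=q^3\sum_{\beta_0\,(q)}\Big|\sum_{\beta\equiv\beta_0\,(q)}c_\xi(\beta)\Big|^2=\sum_{\mathbf{a}\,(q)}|\widehat{c}_\xi(\mathbf{a}/q)|^2 .
\]

\emph{Step 4: rows and columns.} Expand both weights by \eqref{weight}, and fix $D$, $(d_1,\rho_1)$ and $(d_2,\rho_2)$. Let $d$ be the least common multiple of $d_1$ and $d_2$, and let $q=|D|dW_1$. Let $\mathcal{K}(\beta_1,\beta_2)$ be the indicator function of the conditions
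\[
D\mid\beta_1\times\beta_2,\qquad v_i\in(v_0+W\Z^2)\cap\Lambda(d_i,\rho_i)\quad(i=1,2),
\]
together with the conditions that both $\beta_i$ are primitive modulo $q$ and invertible modulo $d$. The latter hold on the support of $c$, because the prime factors of $d$ are less than $z$. The function $\mathcal{K}$ has period $q$ in each variable. We claim that each of its rows and columns has density at most
\begin{equation}\label{dens}
\frac{\tau(d)}{D^2d}.
\end{equation}

Call the fixed variable $\beta$ and the other one $\beta'$. We work one prime at a time, with $p^j\,\|\,D$. The first condition says that $\beta'$ is a scalar multiple of $\beta$ modulo $p^j$, which has density $p^{-2j}$. This suffices when $p\nmid d$.

If $p\mid d$, then for some $i$ a non-zero linear form in $v_i$ vanishes modulo $p$. As a function of $\alpha\beta_i\in\OO/p\OO$, this form is not a multiple of $\ell$. It therefore equals $\ell(\varpi\alpha\beta_i)$ for some $\varpi\in\OO$ which is not a scalar modulo $p$. The condition becomes
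\begin{equation}\label{det}
\det(\beta_1,\beta_2,\varpi\beta_i)\equiv0\pmod{p^{j+1}}.
\end{equation}
Since $\beta$ is invertible, $\beta$ and $\varpi\beta$ are linearly independent modulo $p$. So the linear form $m(u)=\det(\beta,u,\varpi\beta)$ is non-zero modulo $p$.

If $j=0$, then \eqref{det} is an equation of degree at most two in $\beta'$. On writing $\beta'=\beta+u$, its linear part is $\pm m(u)$, for either value of $i$. Its solutions therefore have density at most $2/p$. If $j\geq1$, write $\beta'=s\beta+p^ju$ with $p\nmid s$. Then \eqref{det} reads $m(u)\equiv0\pmod p$, for either value of $i$, and the total density is at most $p^{-2j-1}$. This proves \eqref{dens}.

By Schur's test and the bound $|D|>\Delta/Y$,
\[
\sum_{\beta_1,\beta_2}c_{\xi_1}(\beta_1)\overline{c_{\xi_2}(\beta_2)}\,\mathcal{K}(\beta_1,\beta_2)\ll\frac{Y}{\Delta}\cdot\frac{\tau(q)}{q}\big(E_{\xi_1}(q)+E_{\xi_2}(q)\big).
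\]
For given $q$, the choices of $D$, $d_i$ and $\rho_i$, counted with their coefficients, have total size $O(\tau(q)^C)$. Moreover $q\ll\Delta z^2$, so $q\leq Q:=BX^{-\delta}$. We shall show that, for any $A_2$ and sufficiently large $A'$,
\begin{equation}\label{var}
\sum_{q\leq Q}\frac{\tau(q)^C}{q}E_\xi(q)\ll(1+|\xi|)^8B^6\LL^{-A_2}.
\end{equation}
The remaining part of $\mathcal{U}$ is then $O(Y^{15}B^6\Delta^{-1}\LL^{-A_2})$. Since $B^6/\Delta=X^2\Delta$, this gives \eqref{goal}.

\emph{Step 5: large moduli.} On reducing the fractions to lowest terms, the left side of \eqref{var} becomes
\[
\ll\LL^{O(1)}\sum_{q\leq Q}\frac{\tau(q)^C}{q}\sum_{\substack{\mathbf{a}\,(q)\\ (\mathbf{a},q)=1}}|\widehat{c}_\xi(\mathbf{a}/q)|^2 .
\]
Consider the reduced fractions with $q\sim Q_1\leq Q$. Only $O(1+Q_1^2/B)$ of them lie within $1/B$ of a given one, $\mathbf{a}'/q'$. Indeed, each $q$ supplies at most one. If it differs from $\mathbf{a}'/q'$, then for some coordinate $j$ the integer $n=a_jq'-a'_jq$ satisfies $0<|n|\ll Q_1^2/B$. With $f=(a'_j,q')$, we have $f\mid n$, and $n$ determines $q$ modulo $q'/f$. This leaves $O(f)$ values of $q$ for each $n$, which proves the assertion.

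By the large sieve, the range $q\sim Q_1$ therefore contributes
\[
\ll\LL^{O(1)}Q_1^{\varepsilon-1}(1+Q_1^2/B)B^6\ll\LL^{O(1)}B^6(Q_1^{-1/2}+X^{-\delta/2}).
\]
This disposes of $q>\LL^{A_3}$, for a suitable $A_3$.

\emph{Step 6: small moduli.} It remains to show that, for $q\leq\LL^{A_3}$ and $A'\geq3A_3$,
\begin{equation}\label{small}
\sum_{\beta\equiv\beta_0\,(q)}c_\xi(\beta)\ll(1+|\xi|)^4B^3\LL^{-A'}.
\end{equation}
We may assume that $\beta_0\neq0$ generates $\fc/q\fc$, since otherwise the sum vanishes. Detect the congruence by averaging $\chi(\beta/\beta_0)$ over the characters $\chi$ of $(\OO/q\OO)^\times$. Put $h_\xi(u)=h(u)e(\xi\cdot u)$. Poisson summation over the units gives
\[
\sum_{\upsilon\in\OO^\times}\chi(\upsilon)h_\xi(\upsilon\beta/B)=\int\widetilde{h}_\xi(\psi_\infty)\psi_\infty(\beta/B)\,d\psi_\infty .
\]
The integral is over the characters for which $\chi\psi_\infty$ is trivial on units. These form a coset of the dual of $(K\otimes\R)^\times/\OO^\times$, so those with $\|\psi_\infty\|\leq t$ have measure $O(t^3)$ for $t\geq1$. The Mellin transform satisfies $\widetilde{h}_\xi(\psi_\infty)\ll(1+|\xi|)^4(1+\|\psi_\infty\|)^{-4}$.

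Up to a constant of modulus one, $\chi(\beta/\beta_0)\psi_\infty(\beta/B)$ equals $\psi(\fb)$ for a Hecke character $\psi$ modulo $q$. We use \eqref{SW} when $\|\psi_\infty\|\leq\LL^{A'}$ and the trivial bound $O(B^3)$ otherwise. This gives \eqref{small}, and hence \eqref{var} when $A'$ is large.
\end{proof}

\subsection{Detecting primes}

Let $\theta\leq\sigma\leq1/600$ and $y=N^\sigma$. Put $t(\fa)=\log\Nm\fa/\log N$, so that $t(\fn_v)=1+o(1)$ in all our sums. For a function $\varphi$ of $j$ variables, define
\begin{align*}
M_j(\varphi)&=\frac1T\Big\langle w\one_y\sum_{\fp_1\cdots\fp_j=\fn_v}\varphi(t(\fp_1),\dots,t(\fp_j))\Big\rangle,\\
I_j(\varphi;u)&=\int_{\substack{t_1+\dots+t_j=u\\ t_i\geq\sigma}}\varphi(t_1,\dots,t_j)\frac{dt_1\cdots dt_{j-1}}{t_1\cdots t_j},\qquad I_j(\varphi)=I_j(\varphi;1).
\end{align*}
The factorisations into prime ideals are ordered. Lemma \ref{l2} with $\delta=1/20$ bounds $\limsup M_j(1)$ in terms of $\sigma$ alone.

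\begin{lem}\label{l4}
Let $j\geq2$, and let $\varphi$ be continuous on $[\sigma,1]^j$. Suppose that at each point of its support some subsum of the coordinates lies in $(1/3,1/2)$. Then
\[
\limsup_{X\to\infty}|M_j(\varphi)-I_j(\varphi)|
\]
is bounded by a quantity which depends only on $\theta$, $\sigma$ and $\varphi$, and which tends to zero with $\theta$.
\end{lem}

\begin{proof}
By a partition of unity and symmetry, we may suppose that $t_1+\dots+t_i$ lies in a compact subset of $(1/3,1/2)$ on the support, where $1\leq i<j$. Choose a continuous $\chi\geq0$ which equals $1$ on this set and is supported in $[1/3+2\delta,1/2-2\delta]$, for some $\delta>0$. We may assume that $\theta\leq\delta/60$. By the Weierstrass approximation theorem it suffices to treat
\[
\varphi=\chi(t_1+\dots+t_i)\,\varphi_1(t_1,\dots,t_i)\,\varphi_2(t_{i+1},\dots,t_j),
\]
where $\varphi_1$ and $\varphi_2$ are monomials.

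For $y$-rough ideals let $b_1(\fb)$ and $a(\fa)$ be the sums of $\varphi_1$ and $\varphi_2$ over the ordered factorisations into $i$ and $j-i$ primes respectively. Let both functions vanish on other ideals, and let $b_0$ be the indicator function of the $z$-rough ideals. Split $\Nm\fb$ into dyadic ranges and put $u=\log B^3/\log N$. By \eqref{sqf} and the continuity of $\chi$,
\begin{equation}\label{Mj}
M_j(\varphi)=\frac1T\sum_B\chi(u)\Big\langle w\sum_{\substack{\fa\fb=\fn_v\\ \Nm\fb\sim B^3}}a(\fa)b_1(\fb)\Big\rangle+o(1).
\end{equation}

Take $A'$ from Lemma \ref{l3} with $A=k+2$. Divide $[B^3,2B^3)$ into $\lceil\LL^{2A'}\rceil$ equal intervals $J$. The prime ideal theorem, with its classical error term, gives
\[
\sum_{\Nm\fb\in J}b_1(\fb)=\frac{|J|}{\log N}\big(I_i(\varphi_1;u)+o(1)\big),\qquad
\sum_{\Nm\fb\in J}b_0(\fb)=\frac{|J|}{\log N}\Big(\frac{\omega(u/\theta)}{\theta}+o(1)\Big).
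\]
Here $\omega$ is Buchstab's function, and $\omega(s)\to e^{-\gamma}$ as $s\to\infty$. Let $\kappa_J$ be the exact ratio of the first sum to the second. Put $b(\fb)=b_1(\fb)-\kappa_Jb_0(\fb)$ for $\Nm\fb\in J$.

We check \eqref{SW}. If $\psi$ agrees with $\Nm^{is}$ away from its modulus, the sum is $O(|s|B^3\LL^{-2A'})$, because $b$ sums to zero on each $J$. For all other $\psi$ we use the Siegel--Walfisz theorem for Hecke characters \cite{Mi}. It states that, for every $A''$, such a character of size at most $(\log x)^{A''}$ satisfies
\[
\sum_{\Nm\fp\leq x}\psi(\fp)\ll_{A''}x(\log x)^{-A''}.
\]
Fix all but one of the prime factors of $\fb$, and sum by parts over the remaining one, whose norm is at least $z$. This shows that the sums of $b_0\psi$ and $b_1\psi$ over each $J$ are smaller than $B^3$ by any power of $\LL$. Hence \eqref{SW} holds.

By Lemma \ref{l3} we may replace $b_1$ by $\kappa_Jb_0$ in \eqref{Mj}. All terms are now non-negative, $u=1-t(\fa)+o(1)$, and $\Nm\fa\leq N^{2/3-\delta}$. Apart from the vectors counted in \eqref{sqf}, we have $b_0(\fn_v/\fa)=\one_z(v)$. Apply Lemma \ref{l2} with $\theta$ and $\delta/2$ in place of $\sigma$ and $\delta$. This gives
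\[
M_j(\varphi)=\big(1+O(e^{-\delta/(2\theta)})\big)\sum_\fa\frac{a(\fa)}{\Nm\fa}\,\chi(u)I_i(\varphi_1;u)\frac{e^{-\gamma}}{\omega(u/\theta)}+o(1),
\]
where now $u=1-t(\fa)$. The last factor tends to $1$ uniformly as $\theta\to0$. Without it, the sum tends to $I_j(\varphi)$ by the prime ideal theorem.
\end{proof}

\begin{lem}\label{l5}
There is an absolute constant $\theta>0$ such that, for large $X$,
\[
\langle w\one[F\text{\rm\ prime}]\rangle\geq T/2 .
\]
\end{lem}

\begin{proof}
Let $H(t_1,\dots,t_j)=\sum(-1)^{|I|}$, summed over the subsets $I$ with $\sum_{i\in I}t_i\leq1/2$. Lemma \ref{l2} with $\delta=1/20$ gives
\begin{align*}
\sum_j\frac{M_j(H)}{j!}&=\frac1T\sum_{\substack{\fa\ y\text{-rough}\\ \Nm\fa\leq N^{1/2}}}\mu(\Nm\fa)\langle w\one_\fa\one_y\rangle\\
&=\frac{e^{-\gamma}}{\sigma}\sum_{i\geq0}\frac{(-1)^i}{i!}\int_{\substack{t_1+\dots+t_i\leq1/2\\ t_1,\dots,t_i\geq\sigma}}\frac{dt_1\cdots dt_i}{t_1\cdots t_i}+O(\sigma^{-2}e^{-1/(20\sigma)})+o(1),
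\end{align*}
with an absolute $O$-constant.

Make the same computation for the integers in $(N,2N]$, with $w=1$ and $T=N/\log N$. There Lemma \ref{l2} is the classical fundamental lemma, and $M_j(H)\to I_j(H)$ by the prime number theorem. So $\sum_jI_j(H)/j!$ satisfies the same estimate. We may therefore fix an absolute $\sigma$ such that
\begin{equation}\label{comp}
\Big|\sum_j\frac{M_j(H)-I_j(H)}{j!}\Big|\leq\frac18+o(1).
\end{equation}
The term $j=1$ is $T^{-1}\langle w\one[F\text{ prime}]\rangle-1$. There are $O(1/\sigma)$ other terms.

Let $j\geq2$, and let $\delta'>0$ be small. Choose a continuous function $\phi:[\sigma,1]^j\to[0,1]$ with the following two properties.
\begin{itemize}
\item On its support, every subsum is at distance at least $\delta'$ from $1/3$ and $1/2$, and $|\sum t_i-1|\leq\delta'/2$.
\item It equals $1$ when all these distances are at least $2\delta'$ and $|\sum t_i-1|\leq\delta'/4$.
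\end{itemize}
Then $H\phi$ is continuous. We check that it satisfies the hypothesis of Lemma \ref{l4}, working on the support of $\phi$. If some $t_i>1/2$, the other coordinates sum to less than $1/2$, and $H$ vanishes near the point. If some $t_i\in(1/3,1/2)$ there is nothing to prove. Otherwise every $t_i\leq1/3-\delta'$, and the first partial sum exceeding $1/3$ is at most $2/3-2\delta'$. Then it or the complementary sum lies in $(1/3,1/2)$.

For large $X$, a vector $v$ contributes to $M_j(H(1-\phi))$ only if $\fn_v$ has a divisor $\fa$ with $t(\fa)$ within $2\delta'$ of $1/3$ or $1/2$. By Lemma \ref{l2} and the prime ideal theorem, this quantity is $O(\delta')+o(1)$, with a constant depending only on $\sigma$. The same bound holds for $I_j(H(1-\phi))$. We fix an absolute $\delta'$ so that these terms contribute at most $1/8+o(1)$ to \eqref{comp}.

Finally, Lemma \ref{l4} lets us fix an absolute $\theta$ so that the terms involving $H\phi$ contribute at most $1/8+o(1)$. The term $j=1$ is then at most $3/8+o(1)$ in absolute value.
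\end{proof}

\subsection{The proof of Theorem \ref{t3}}

Take $\theta$ from Lemma \ref{l5} and put $R=z^{1/3}$. Let $f$ be a smooth symmetric function on $[0,\infty)^k$, supported where $\sum t_i\leq1$. Let $f_i$ be its restriction to $t_i=0$, and put
\[
I=\int\Big(\prod_j\partial_j\,f\Big)^2,\qquad J=\int\Big(\prod_{j\neq i}\partial_j\,f_i\Big)^2 .
\]
By Maynard \cite[Proposition 4.3]{M} and smooth approximation, for large $k$ we can choose $f$ with $I>0$ and $kJ\geq\frac12I\log k$. Define
\[
\nu(v)=\Big(\sum_{\substack{d_j\mid F_j(v)\\ (d_j,W)=1}}\mu(d_1)\cdots\mu(d_k)\,f\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\Big)^2,
\]
and let $\nu_i$ be the same expression with $d_i=1$. On primitive vectors, $\nu_i$ is a weight \eqref{weight} for $F=F_i$, with $d\leq R^2$. If $\Phi(v/X)\neq0$ and $F_i(v)$ is prime, then $\nu(v)=\nu_i(v)$. The lattice point count in Lemma \ref{l1}, with $\fa=(1)$, applies to arbitrary lines $\rho_p$. It shows that $\langle\nu\rangle-Z\,\E[\nu]$ is negligible.

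We compute the expectations by the method of \cite[Lemma 4.1]{P}. Write
\[
f(t)=\int\widehat f(\xi)e^{-\sum_j(1+i\xi_j)t_j}\,d\xi,
\]
with $\widehat f$ rapidly decreasing. Put $s_j=(1+i\xi_j)/\log R$ and $s'_j=(1+i\xi'_j)/\log R$. Then
\[
\E[\nu]=\iint\widehat f(\xi)\widehat f(\xi')\prod_{p\nmid W}\Big(1-\sum_jg_j(p)\big(p^{-s_j}+p^{-s'_j}-p^{-s_j-s'_j}\big)\Big)\,d\xi\,d\xi'.
\]
The product is $O(\LL^{3k})$, so we may restrict to $|\xi|,|\xi'|\leq\LL^{1/2}$. Let $\zeta_j(s)=\prod_{p\nmid W}\zeta_{j,p}(s)$ be the Dedekind zeta function of $K_j$ without the factors above $W$, and let $r_j$ be its residue at $1$. The Euler product equals
\[
\prod_j\frac{\zeta_j(1+s_j+s'_j)}{\zeta_j(1+s_j)\zeta_j(1+s'_j)}
\]
times a product whose factors are uniformly $1+O(p^{-2})$. It is therefore asymptotic to
\[
\frac{\mathfrak{S}}{(\log R)^k}\prod_j\frac{(1+i\xi_j)(1+i\xi'_j)}{2+i\xi_j+i\xi'_j},
\]
where
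\[
\mathfrak{S}=\frac1{r_1\cdots r_k}\prod_{p\nmid W}\Big\{\Big(1-\sum_jg_j(p)\Big)\prod_j\zeta_{j,p}(1)\Big\}>0 .
\]
Integrating, we obtain $\E[\nu]=(I+o(1))\mathfrak{S}(\log R)^{-k}$.

For $\E[\nu_i\one'_z]$, with $F=F_i$, the term $j=i$ in each Euler factor is replaced by $g_i(p)\one[p<z]$. The $i$th quotient of zeta functions is then replaced by
\[
\prod_{p<z,\ p\nmid W}\zeta_{i,p}(1)^{-1}=\frac{e^{-\gamma}+o(1)}{r_i\log z},
\]
and the absolutely convergent product has the same limit as before. So the quantity \eqref{T} attached to $\nu_i$ is
\[
T=\Big(\frac{\theta J}{3}+o(1)\Big)Z\mathfrak{S}(\log R)^{-k}\gg X^2\LL^{-k}.
\]
Lemma \ref{l5} now gives
\[
\frac{1}{\langle\nu\rangle}\Big\langle\nu\sum_{i=1}^k\one[F_i\text{ prime}]\Big\rangle\geq\frac{\theta kJ}{6I}+o(1)\geq\frac{\theta}{12}\log k+o(1).
\]
Since $\nu\geq0$, Theorem \ref{t3} follows with $c=\theta/13$.

\section{Cubic surfaces}

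\subsection{Tangent plane sections}

From now on $k$ is a fixed integer with $k\geq k_0$ and $c\log k\geq4$. Let $S$ be a non-singular surface given by an integral cubic form, and let $U$ be the complement of its $27$ lines. We assume that $S$ has a rational point. Then $S$ is unirational over $\Q$ \cite{K}, so we may fix $P_0\in U(\Q)$.

For $P\in U$ let $\Pi_P$ be the tangent plane and put $C_P=S\cap\Pi_P$. Since no line of $S$ passes through $P$, this is a geometrically integral cubic whose only singularity is a double point at $P$. The lines through $P$ in $\Pi_P$ parametrise $C_P$ by four binary cubic forms without a common zero. A \emph{successor} of $P$ is a point of $U\cap C_P$ other than $P$.

Let $Y$ be the variety of \emph{chains} $(P_1,P_2,P_3)$ in which each $P_j$ is a successor of $P_{j-1}$. It is built in three steps, each giving a dense open subset of a projectivised tangent bundle over the previous one. So $Y$ is a smooth rational threefold over $\Q$. The maps $Y\to S$ given by $P_2$ and by $P_3$ are dominant, because the curves $C_P$ are distinct for distinct $P$.

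The variety $Y$ satisfies weak approximation, and still does so after any thin subset of $Y(\Q)$ is removed. Indeed, by \cite[Theorem 3.5.3]{S}, a thin set fails to be dense at some finite set of places disjoint from any given finite set.

A \emph{triple point} of a cubic surface, over any field, is a geometric point at which some plane section has multiplicity at least three. On $S$ these are the finitely many Eckardt points. Let $L$ be a primitive integral linear form.
\begin{itemize}
\item $L$ is \emph{general} if $S\cap\{L=0\}$ is a smooth curve containing no triple point of $S$.
\item $L$ is \emph{$p$-regular} if, modulo $p$, this section is a geometrically integral cubic containing no triple point of the reduction $\bar S$.
\end{itemize}
A general form is $p$-regular, with smooth reduced section, for all but finitely many $p$.

\subsection{Local conditions}

Let $L_1,\dots,L_k$ be primitive linear forms. A point $P\in U(\Q_p)$ is \emph{good} if all the $L_i$ take unit values at a primitive coordinate vector of $P$. It is \emph{fair} if the reduction of $\Pi_P$ is none of the planes $L_i=0$. Good points are fair, since $P\in\Pi_P$.

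\begin{lem}\label{l6}
There is an absolute constant $p_1$ such that the following holds whenever $p>p_1$ and all the $L_i$ are $p$-regular. Every point of $U(\Q_p)$ has a fair successor over $\Q_p$, and every fair point has a good one.
\end{lem}

\begin{proof}
Let $P\in U(\Q_p)$. The surface $\bar S$ contains no plane, since it has an integral plane section. So the reduction $\bar C$ of $C_P$ is a plane cubic.

Suppose first that $\bar C$ has a geometrically irreducible component $\Gamma$ of multiplicity one which is defined over $\F_p$. Then $\Gamma$ has $p+O(\sqrt p)$ points over $\F_p$ which are smooth on $\bar C$, and hence on $\bar S$. By Hensel's lemma each of them lifts to a successor of $P$. Each section $\bar S\cap\{L_i=0\}$ has at most one singular point. If we avoid these points, the tangent plane to $\bar S$ is none of the planes $L_i=0$, and the successor is fair.

If $P$ itself is fair, then $\Gamma$ lies in none of the planes $L_i=0$. Otherwise it would be the whole integral section, which spans that plane. We can then avoid the at most $3k$ points of $\Gamma$ on these planes, and the successor is good.

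In the remaining case, $\bar C$ is a triple line or a union of three conjugate lines. Every $\F_p$-point of $\bar C$ is then a triple point of $\bar S$. So every successor of $P$ over $\Q_p$ is good.
\end{proof}

\begin{lem}\label{l7}
Let $L_1,\dots,L_k$ be general, with any four of them linearly independent. Suppose that for each $p$ there is a chain in $Y(\Q_p)$ whose endpoint $P_3$ is good. Then some four of the $L_i$ form the rows of a matrix $g$ such that the prime points of $gS$ are dense in a non-empty open subset of $(gS)(\R)$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a finite set of primes, outside which $p>p_1$ and every $L_i$ is $p$-regular with smooth reduced section. For $p\notin\Sigma$ every $P\in U(\Q_p)$ is fair, because the reduction of $C_P$ is singular.

Put $E_i=S\cap\{L_i=0\}$. We claim that the rational chains for which $\Pi_{P_2}$ contains a rational point of $E_i$ form a thin set. The variety of pairs consisting of a chain and a point of $E_i\cap\Pi_{P_2}$ is generically finite over $Y$, so it suffices to show that it has no rational section. A section would give a rational map from $Y$ to the genus one curve $E_i$, and such a map is constant. Then all tangent planes of $S$ would pass through one point. The corresponding directional derivative of the cubic form would vanish on $S$, and hence identically, so $S$ would be a cone. This proves the claim. For the same reason, the chains for which $\Pi_{P_2}$ contains a line $L_i=L_j=0$ form a proper closed subset.

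By weak approximation, the rational chains which avoid these sets, and whose endpoint is good at every $p\in\Sigma$, are dense in $Y(\R)$. Fix one and put $C=C_{P_2}$. For every $p$, the curve $C$ has a smooth good $\Q_p$-point. For $p\in\Sigma$ we take $P_3$, and for $p\notin\Sigma$ we use Lemma \ref{l6}.

Parametrise $C$ by a vector $\phi$ of integral binary cubic forms, and put $F_i=L_i\circ\phi$. A rational zero of $F_i$ would give a rational point of $E_i\cap\Pi_{P_2}$, so $F_i$ is irreducible over $\Q$. The $F_i$ are pairwise non-proportional, because $C$ spans $\Pi_{P_2}$.

We next remove the fixed prime divisors of $F_1\cdots F_k$. They form a finite set $\Sigma'$. By weak approximation on $\PP^1$ and a substitution in $\mathrm{SL}_2(\Z)$, we may suppose that $[\phi(1,0)]$ is good at each $p\in\Sigma'$. Let $M$ be the part of the content of $\phi(1,0)$ composed of primes in $\Sigma'$, and replace $\phi(x,y)$ by $M^{-1}\phi(x,My)$. This still has integral coefficients. All the $F_i(1,0)$ are now units at the primes in $\Sigma'$. At other primes $M$ is a unit, so no new fixed divisor appears.

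Theorem \ref{t3} now applies. Every open cone contains infinitely many primitive $v$ for which four of the $F_i(v)$ are prime. With finitely many exceptions these primes have distinct absolute values, so they form a primitive vector. For a set $I$ of four indices, let $\mathcal{P}_I\subset S(\Q)$ be the set of points which $(L_i)_{i\in I}$ maps to prime points. We have shown that $P_3$ lies in the real closure of $\bigcup_I\mathcal{P}_I$.

This closure therefore contains the image of $Y(\R)$ in $S(\R)$. The image has non-empty interior, since the map is dominant and $Y(\R)$ is Zariski dense in $Y$. As there are only finitely many $I$, the closure of some $\mathcal{P}_I$ has non-empty interior.
\end{proof}

\subsection{The proof of Theorem \ref{t1}}

The endpoints of rational chains are Zariski dense in $S$. Choose $3k+1$ of them, with primitive coordinate vectors $Q_1,\dots,Q_{3k+1}$, such that any four are linearly independent. Let $D$ be the product of the corresponding $4\times4$ determinants. Let $\mathcal{H}$ be the set of general forms $L$ with $(L(Q_1),D)=1$. It has positive density in $\Z^4$.

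Take $L_1,\dots,L_k\in\mathcal{H}$, with any four linearly independent. If $p\mid D$, then $Q_1$ is good at $p$. If $p\nmid D$, then each $L_i$ vanishes modulo $p$ on at most three of the $Q_j$, so some $Q_j$ is good at $p$. Thus Lemma \ref{l7} applies.

Let $n$ be the number of forms in $\mathcal{H}$ of height at most $H$. Let $n'$ be the number of matrices of height at most $H$ satisfying the conclusion of the theorem. All but $o(n^k)$ of the $k$-tuples have any four members independent, so
\[
(1-o(1))n^k\leq\binom k4n'n^{k-4}.
\]
Hence $n'\gg n^4\gg H^{16}$, as required.

\subsection{The proof of Theorem \ref{t2}}

Fix a primitive linear form $L$. In the $20$-dimensional space of cubic forms, consider the following two conditions.
\begin{itemize}
\item The restriction to $L=0$ has a linear factor. This has codimension two.
\item There is a triple point on $L=0$. The point and a plane through it depend on four parameters and impose six linear conditions, so this has codimension at least two.
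\end{itemize}
These define a closed subscheme $\mathcal{Z}$ over $\Z$, and $L$ is $p$-regular unless the form reduces into $\mathcal{Z}$ modulo $p$. The number $\#\mathcal{Z}(\F_p)$ is $O(p^{18})$. It is independent of $L$, since $\mathrm{GL}_4(\Z)$ is transitive on primitive linear forms.

Ekedahl's sieve \cite{E} states that the integral points which reduce into a subscheme of codimension at least two modulo some prime $p>M$ have upper density tending to zero as $M\to\infty$. Hence the cubic forms for which $L$ fails to be $p$-regular for some $p>p_0$ have upper density at most
\begin{equation}\label{ek}
\sum_{p>p_0}\frac{\#\mathcal{Z}(\F_p)}{p^{20}}\ll\frac1{p_0},
\end{equation}
with an absolute constant.

Let $p_0>p_1$ be large, and put $\kappa=\prod_{p\leq p_0}(1-1/p)\gg1/\log p_0$. Choose a finite set $\mathcal{H}$ of primitive linear forms, consisting of one lift of each element of $\prod_{p\leq p_0}(\F_p^4\setminus\{0\})$, such that any four are linearly independent. Let $\mathcal{G}$ be the set of matrices whose rows are four distinct members of $\mathcal{H}$.

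Outside a set of cubic forms of density zero, $S$ is non-singular and every $L\in\mathcal{H}$ is general. By \eqref{ek} and Markov's inequality, outside a further set of upper density $O(\log p_0/p_0)$, at most $\frac12\kappa\#\mathcal{H}$ members of $\mathcal{H}$ fail to be $p$-regular for some $p>p_0$. We take $p_0$ so large that this upper density is at most $\varepsilon$ and $\frac12\kappa\#\mathcal{H}\geq k$.

Let $S$ be one of the remaining surfaces, and suppose that it has a rational point. Fix $P_0$ and a rational chain, and let $Q$ be a primitive coordinate vector of its endpoint. At least $\kappa\#\mathcal{H}$ members $L$ of $\mathcal{H}$ have $L(Q)$ coprime to every $p\leq p_0$. Among them we can choose $L_1,\dots,L_k$ which are $p$-regular for all $p>p_0$.

For $p\leq p_0$ our rational chain has a good endpoint. For $p>p_0$, three applications of Lemma \ref{l6} give a chain over $\Q_p$ with a good endpoint. By Lemma \ref{l7}, the prime points of $gS$ are Zariski dense for some $g\in\mathcal{G}$. This proves the second assertion.

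Bhargava \cite[Theorem 2]{Bh} proved that a positive proportion of integral ternary cubic forms have a non-trivial rational zero. As observed in \cite{BLS}, restriction to $x_3=0$ then shows that the quaternary cubic forms with such a zero have lower density $c_0>0$. Take $\varepsilon=c_0/2$. For each large $H$, some $g\in\mathcal{G}$ serves for $\gg H^{20}$ forms $f$ of height at most $H$. The map $f\mapsto f\circ\mathrm{adj}(g)$ is injective, and it produces an integral form of height $O(H)$ defining $gS$. This proves the first assertion.

\end{document}
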